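\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Ls}{\mathcal{L}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The best Sobolev constant]{The best Sobolev constant on contractible Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
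\thanks{{\em Math Subject Classification} 46E35, 49Q20, 53C30, 43A80}

\begin{abstract}
We prove that a Lie group diffeomorphic to $\R^d$, with any left-invariant Riemannian metric, satisfies the isoperimetric inequality of the space form of curvature $-h^2/(d-1)^2$, where $h$ is the norm of the differential of the modular function. Equality for a single set forces constant curvature. In particular, hyperbolic space has the smallest isoperimetric profile among simply connected solvable groups of given dimension and positive Cheeger constant. We deduce that the best constant of every critical Sobolev embedding on a contractible group is exactly the Euclidean one, whereas on any other connected Lie group it is unbounded as the metric varies.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the exact value of the constants in the Sobolev embeddings on noncommutative Lie groups, and with the isoperimetric inequality that lies behind them.

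Let $\Delta$ be the positive Laplacian on $\R^d$, let $1<p<q<\infty$ and $\alpha=d(\frac1p-\frac1q)$. The best constant in the Sobolev inequality of order $\alpha$ is the norm $E(p,q,d)$ of $\Delta^{-\alpha/2}$ from $L^p$ to $L^q$. By scaling, it is also the norm of $(\tau I+\Delta)^{-\alpha/2}$ for every $\tau>0$. Lieb~\cite{Lieb} computed it when $q$ is the conjugate exponent $p'$ of $p$, and hence also when $p=2$ or $q=2$.

\smallskip

On a noncompact Lie group $G$ with left Haar measure $\lambda$, a system $\bX$ of left-invariant vector fields gives rise to an operator $\Ls$ and to Sobolev spaces $L^p_\alpha(\lambda)$, see~\cite{BPTV}. Bruno, Peloso and Vallarino~\cite{BPV} bounded the constant of the embedding $L^p_\alpha(\lambda)\hookrightarrow L^q(\lambda)$ by an explicit function of $p$ and $q$, times an unspecified factor depending on $G$ and $\bX$. We identify the best constant when $G$ is contractible and $\bX$ is a basis of the Lie algebra, so that $\Ls$ is the Laplacian of a left-invariant Riemannian metric. The contractible groups include all simply connected solvable groups and the universal cover of $\mathrm{SL}_2(\R)$. Every homogeneous Hadamard manifold, in particular every symmetric space of noncompact type, is isometric to one of them~\cite{AW}.

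Our main result is geometric. Let $\delta$ be the modular function of $G$ and $h=|\nabla\delta(e)|$. Denote by $I_h(v)$ the perimeter of a ball of volume $v$ in the simply connected space of dimension $d=\dim G$ and constant curvature $-h^2/(d-1)^2$. We prove in Theorem~\ref{teo:iso} that, if $G$ is contractible, the perimeter of every set $\Omega$ of finite positive measure satisfies
\begin{equation}\label{main}
P(\Omega)\geq I_h(\lambda(\Omega)),
\end{equation}
and that equality for one set forces $G$ to have constant curvature. No curvature bound is assumed. When $G$ is solvable, $h$ is its Cheeger constant~\cite{PS}. In that case~\eqref{main} contains both the sharp small-volume constant and the sharp linear isoperimetric inequality. It is the best lower bound in terms of dimension and Cheeger constant, because the model space is itself a solvable group.

As a consequence we obtain, in Theorem~\ref{teo:embed}, a dichotomy for connected Lie groups. If $G$ is contractible, then
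\[
\|(\tau I+\Ls)^{-\alpha/2}\|_{L^p(\lambda)\to L^q(\lambda)}=E(p,q,d)
\]
for every left-invariant metric, every $\tau\geq0$ and all $p,q$. If it is not, this norm is unbounded as the metric varies. We also obtain a Moser--Trudinger inequality with the Euclidean supremum as a bound, and the best constants for relatively invariant measures.

\smallskip

The order of growth of the isoperimetric profile of a homogeneous manifold was determined by Pittet~\cite{Pittet}. Sharp bounds have come from two sources. The first is curvature. The generalized Cartan--Hadamard conjecture was recently proved~\cite{OAI,ADNR}; see also~\cite{CGW}, and~\cite{Kalaj} for the exact profile of symmetric spaces of rank one. It compares a simply connected manifold of curvature at most $-k^2\leq0$ with the space form of curvature $-k^2$. For homogeneous manifolds~\eqref{main} is at least as strong, since $h\geq (d-1)k$. It gives a hyperbolic bound on symmetric spaces of higher rank, where $k=0$, and it applies to metrics whose curvature takes both signs. The second source is the Brunn--Minkowski inequality, proved by McCrudden~\cite{McC} for unimodular solvable groups and extended by Jing, Tran and Zhang~\cite{JTZ}; see also~\cite{LM}, and the sharp Young inequalities of Wu and Yang~\cite{WY}. When $h=0$, inequality~\eqref{main} is the Euclidean one and can be deduced from results of this kind, so there we claim novelty only for the equality case. To our knowledge, the comparison with hyperbolic space through the modular function is new.

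The proof adapts Gromov's argument~\cite{Gromov}, based on the Knothe map~\cite{Knothe}. A chain of subgroups, not necessarily normal, makes a left-invariant frame triangular. Transport onto a hyperbolic ball then produces the modular term with the right coefficient. Our analysis of equality is inspired by~\cite{FMP}, and related symmetrizations in fibre bundles are in~\cite{MHH}. The passage to Sobolev inequalities follows Talenti~\cite{Talenti} and Bandle~\cite{Bandle}.

Two questions are not settled here. We do not determine the best constant for the genuinely sub-Riemannian structures also considered in~\cite{BPV}. Moreover, on a contractible group which is not solvable the Cheeger constant is larger than $h$, and we do not know whether it can replace $h$ in~\eqref{main}.

\smallskip

Section~\ref{s:setting} fixes the notation and constructs the triangular coordinates. Inequality~\eqref{main} is proved in Section~\ref{s:iso} and its equality case in Section~\ref{s:equal}. Sections~\ref{s:embed}, \ref{s:MT} and~\ref{s:gen} deal with Sobolev constants, the Moser--Trudinger inequality and general measures, respectively.

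\section{Setting and Preliminaries}\label{s:setting}

Throughout, $G$ is a connected Lie group of dimension $d\geq2$, with identity $e$, and $\bX=\{X_1,\dots,X_d\}$ is a basis of its Lie algebra $\gf$ of left-invariant vector fields. We give $G$ the Riemannian metric for which $\bX$ is orthonormal. The Riemannian measure $\lambda$ is a left Haar measure. The modular function $\delta=(\det\Ad)^{-1}$ satisfies
\begin{equation}\label{modular}
\int_G f(xy)\,\dd\lambda(x)=\delta(y)^{-1}\int_G f\,\dd\lambda,\qquad \Div X=(X\delta)(e)\quad (X\in\gf).
\end{equation}
For a continuous positive character $\chi$ we write $\cf(\chi)=|\nabla\chi(e)|$, and we set
\[
h=\cf(\delta),\qquad \kappa=\frac{h}{d-1}.
\]
The operator $\Ls=-\sum_j(X_j^2+(X_j\delta)(e)X_j)$ is the Laplace--Beltrami operator. These objects depend only on the metric, so we are free to change the orthonormal basis.

For $\tau\geq0$ and $\alpha>0$, let
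\begin{equation}\label{sub}
(\tau I+\Ls)^{-\alpha/2}=\frac1{\Gamma(\alpha/2)}\int_0^\infty t^{\alpha/2-1}\e^{-\tau t}\e^{-t\Ls}\,\dd t .
\end{equation}
When $1<p<q<\infty$ and $\alpha=d(\frac1p-\frac1q)$, we denote by $E_\tau(p,q,\bX)\in(0,\infty]$ the norm of this operator from $L^p(\lambda)$ to $L^q(\lambda)$. If $\tau>0$, it is the best constant of the embedding $L^p_\alpha(\lambda)\hookrightarrow L^q(\lambda)$ for the norm $\|(\tau I+\Ls)^{\alpha/2}f\|_{L^p(\lambda)}$. This covers the shift used in~\cite{BPV}.

We write $P(\Omega)$ for the perimeter of a measurable set, $\partial^*\Omega$ for its reduced boundary, $\nu$ for the outer unit normal and $\sigma$ for the $(d-1)$-dimensional Hausdorff measure; see~\cite{Maggi,Ritore}. The volume of the unit ball of $\R^n$ is $\omega_n$.

Let $\Hy$ be the simply connected $d$-dimensional space of constant curvature $-\kappa^2$. Its isoperimetric sets are the balls~\cite{Schmidt}, and its profile $I_h$ is nondecreasing in $h$. We shall need a formula for $I_h$. Let $\B$ be the open unit ball of $\R^d$, and for $a>\kappa$ put
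\[
w(y)=a-\kappa y_d .
\]
The set $\{w>0\}$ with the metric $w^{-2}|\dd y|^2$ is a model of $\Hy$, in which $\B$ is a geodesic ball. Its volume takes every value $v>0$ exactly once as $a$ varies. Applying the divergence theorem to $w^{1-d}y$, we get
\begin{equation}\label{model}
v=\int_\B w^{-d}\,\dd y,\qquad
I_h(v)=\int_{\partial\B}w^{1-d}\,\dd\sigma=\int_\B\big(d\,w(y)+hy_d\big)\,w(y)^{-d}\,\dd y .
\end{equation}

A connected Lie group is diffeomorphic to the product of a maximal compact subgroup, which is connected, and a Euclidean space. Thus it is contractible if and only if it has no nontrivial compact subgroup, and this property passes to closed connected subgroups.

\begin{lemma}\label{lem:coord}
Suppose that $G$ is contractible. There are an orthonormal basis $X_1,\dots,X_d$ of $\gf$ and a diffeomorphism $(s_1,\dots,s_d)\colon G\to\R^d$ such that
\begin{itemize}
\item[(i)] $X_js_i=0$ for $i>j$, and $X_js_j>0$;
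\item[(ii)] $\Div X_j=0$ for $j<d$, and $\Div X_d=h$;
\item[(iii)] the level sets of $s_d$ are the cosets $xN$ of a closed contractible subgroup $N$, whose Lie algebra is spanned by $X_1,\dots,X_{d-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that a nontrivial contractible Lie group $L$ has a closed connected subgroup of codimension one. If its Lie algebra is not perfect, there is a homomorphism of $L$ onto $\R$, and we take its kernel, which is connected. Otherwise $L$ has a nontrivial simply connected Levi factor. In the Cartan decomposition $\mathfrak k\oplus\mathfrak p$ of a simple ideal of the Levi subalgebra, $\mathfrak k$ is abelian, since $[\mathfrak k,\mathfrak k]$ generates a compact subgroup. This leaves only $\mathfrak{sl}_2(\R)$. So $L$ maps onto the universal cover of $\mathrm{SL}_2(\R)$ with connected kernel, and we take the preimage of the Iwasawa subgroup of dimension two.

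By iteration we obtain closed contractible subgroups
\[
\{e\}=G_0\subset G_1\subset\dots\subset G_d=G,\qquad \dim G_j=j .
\]
If $h>0$ we choose $G_{d-1}=\ker\delta$. Take an orthonormal basis such that $X_1,\dots,X_j$ span the Lie algebra of $G_j$ for each $j$, and $(X_d\delta)(e)\geq 0$. Then (ii) follows from~\eqref{modular}.

Each $G_j/G_{j-1}$ is a simply connected manifold of dimension one, hence a line. So the bundle $G_j\to G_j/G_{j-1}$ has a smooth section $\gamma_j\colon\R\to G_j$, and
\[
(s_1,\dots,s_d)\mapsto\gamma_d(s_d)\cdots\gamma_1(s_1)
\]
is a diffeomorphism of $\R^d$ onto $G$. The cosets $xG_j$ are the common level sets of $s_{j+1},\dots,s_d$, and $X_j$ is tangent to them. Thus the invertible matrix $(X_js_i)$ is triangular, and $X_js_j$ never vanishes. Changing the sign of $s_j$ if necessary, we get (i). Finally, (iii) holds with $N=G_{d-1}$.
\end{proof}

\section{The isoperimetric inequality}\label{s:iso}

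The following is the main theorem of the paper.

\begin{theorem}\label{teo:iso}
Let $G$ be contractible, and let $\bX$ be any basis of $\gf$. Every measurable set $\Omega$ with $0<\lambda(\Omega)<\infty$ satisfies
\begin{equation}\label{iso}
P(\Omega)\geq I_h(\lambda(\Omega)).
\end{equation}
Equality holds if and only if $G$ is isometric to $\Hy$ and $\Omega$ is a geodesic ball up to a null set.
\end{theorem}

\begin{proof}[Proof of~\eqref{iso}]
We may assume that $P(\Omega)<\infty$. Put $v=\lambda(\Omega)$ and choose $a$ as in~\eqref{model}, so that $g=w^{-d}/v$ is a probability density on $\B$. We use the basis and the coordinates of Lemma~\ref{lem:coord}. By (i),
\begin{equation}\label{vol}
\dd\lambda=\prod_{j=1}^d(X_js_j)^{-1}\,\dd s .
\end{equation}

Choose probability densities $f_n$ which converge to $\mathbf 1_\Omega/v$ in $L^1(\lambda)$, and such that the density of $f_n\lambda$ with respect to $\dd s$ is the sum of a nonnegative function in $C_c^\infty(\R^d)$ and a positive multiple of a Gaussian. All marginal and conditional densities of $f_n\lambda$ are then smooth and positive.

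Let $T^n=(T^n_1,\dots,T^n_d)\colon G\to\B$ be the Knothe map from $f_n\lambda$ to $g\,\dd y$. That is, $T^n_d$ is the increasing function of $s_d$ which carries the law of $s_d$ to that of $y_d$. For $j<d$, the function $T^n_j$ depends on $s_j,\dots,s_d$. It is increasing in $s_j$, and it carries the conditional law of $s_j$ given $s_{j+1},\dots,s_d$ to the conditional law of $y_j$ given $y_i=T_i^n$, $i>j$. By the implicit function theorem $T^n$ is smooth, and $\partial T_j^n/\partial s_j>0$. By (i),
\[
\Lambda_j^n\coloneqq X_jT^n_j=(X_js_j)\,\frac{\partial T_j^n}{\partial s_j}>0 .
\]
The Jacobian matrix of $T^n$ is triangular, so the change of variables formula and~\eqref{vol} give $\prod_j\Lambda_j^n=f_n/g(T^n)$. Hence the geometric mean of $\Lambda_1^n,\dots,\Lambda_d^n$ is
\[
\Gamma_n=(vf_n)^{1/d}\,w(T^n).
\]

Consider the vector field $V_n=\sum_jT_j^nX_j$. It has length less than one, and by (ii)
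\[
\Div V_n=\sum_{j=1}^d\Lambda_j^n+hT_d^n\geq -h .
\]
Let $\zeta_R$ be compactly supported Lipschitz functions which increase to $1$ and satisfy $|\nabla\zeta_R|\leq1/R$. Apply the Gauss--Green formula on $\Omega$ to $\zeta_RV_n$ and let $R\to\infty$. Since $\lambda(\Omega)<\infty$ and $\Div V_n$ is bounded below, we get
\[
\int_\Omega\Div V_n\,\dd\lambda=\int_{\partial^*\Omega}\langle V_n,\nu\rangle\,\dd\sigma .
\]
We rewrite this as
\begin{equation}\label{deficit}
P(\Omega)=A_n+B_n+\int_\Omega\big(d\,\Gamma_n+hT_d^n\big)\,\dd\lambda,
\end{equation}
where
\[
A_n=\int_{\partial^*\Omega}\big(1-\langle V_n,\nu\rangle\big)\,\dd\sigma,\qquad
B_n=\int_\Omega\Big(\sum_{j=1}^d\Lambda_j^n-d\,\Gamma_n\Big)\,\dd\lambda .
\]
Both terms are nonnegative, the second by the inequality between arithmetic and geometric means.

It remains to compute the limit of the integral in~\eqref{deficit}. Since $|r^{1/d}-1|\leq|r-1|$ for $r\geq0$, and $w$ is bounded on $\B$,
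\begin{equation}\label{Gamma}
\int_\Omega|\Gamma_n-w(T^n)|\,\dd\lambda\to0 .
\end{equation}
Moreover, for every bounded Borel function $\psi$ on $\B$,
\[
\int_\Omega\psi(T^n)\,\dd\lambda=v\int_G\psi(T^n)f_n\,\dd\lambda+o(1)=\int_\B\psi\,w^{-d}\,\dd y+o(1).
\]
We take $\psi(y)=d\,w(y)+hy_d$. By~\eqref{model}, the integral in~\eqref{deficit} tends to $I_h(v)$. Therefore
\begin{equation}\label{limit}
P(\Omega)-I_h(v)=\lim_{n\to\infty}(A_n+B_n)\geq0 . \qedhere
\end{equation}
\end{proof}

\begin{remark}
The space $\Hy$ is isometric to the group $\R^{d-1}\rtimes\R$, where $t\in\R$ acts as the dilation by $\e^{\kappa t}$, and for this group $\cf(\delta)=h$. So for every $d$, $h$ and $v$ the right hand side of~\eqref{iso} is the minimum of the perimeter over all contractible groups, metrics and sets with these parameters.
\end{remark}

\section{The equality case}\label{s:equal}

We now complete the proof of Theorem~\ref{teo:iso}. We shall use two standard facts about a set which minimizes the perimeter for its volume in a homogeneous Riemannian manifold, see~\cite{Morgan,Ritore}. It agrees up to a null set with a bounded open set whose boundary is the closure of its reduced boundary. Furthermore, this boundary is smooth near every point at which the set lies on one side of a smooth hypersurface.

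\begin{proof}[Proof of the equality statement]
Suppose that $P(\Omega)=I_h(v)$. Since the isoperimetric sets of $\Hy$ are the balls, it suffices to show that $G$ has constant curvature $-\kappa^2$. We argue by induction on $d$. If $d=2$, then $G$ is $\R^2$ or the affine group of the line, and every left-invariant metric has curvature $-h^2$. Let then $d\geq3$. We keep the notation of Section~\ref{s:iso}, and write $s=s_d$. By~\eqref{limit}, $A_n\to0$ and $B_n\to0$.

\smallskip

\emph{Step 1: the last component of the Knothe map.} Let $F(r)=\lambda(\Omega\cap\{s<r\})/v$, and let $F_n$ be the distribution function of $s$ with respect to $f_n\lambda$. Then $F_n\to F$ uniformly and $F_n'\to F'$ in $L^1(\R)$. The law of $y_d$ with respect to $g\,\dd y$ has density
\begin{equation}\label{marg}
v^{-1}\omega_{d-1}(1-y_d^2)^{(d-1)/2}(a-\kappa y_d)^{-d}.
\end{equation}
Let $\Theta\colon[0,1]\to[-1,1]$ be the inverse of its distribution function. It is continuous, and smooth on $(0,1)$. Thus $T_d^n=\Theta(F_n(s))$ converges uniformly to $\phi(s)$, where $\phi=\Theta\circ F$, and $\phi$ is locally absolutely continuous on $\{0<F<1\}$.

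Since $|V_n-\nu|^2\leq2(1-\langle V_n,\nu\rangle)$ and $A_n\to0$, we obtain
\begin{equation}\label{normal}
\langle\nu,X_d\rangle=\phi(s)\qquad \sigma\text{-a.e.\ on }\partial^*\Omega .
\end{equation}
The integrand of $B_n$ equals $\Gamma_n\sum_j(\ell_j-1-\log\ell_j)$, where $\ell_j=\Lambda_j^n/\Gamma_n$. By~\eqref{Gamma} and the bound $w\geq a-\kappa>0$, it follows that $\Lambda_d^n-w(T^n)\to0$ in measure on $\Omega$. Now $\Lambda^n_d=(X_ds)\,\Theta'(F_n(s))F_n'(s)$, and $0<F(s)<1$ a.e.\ on $\Omega$. Passing to a subsequence, we get
\begin{equation}\label{ode0}
(X_ds)\,\phi'(s)=a-\kappa\phi(s)\qquad\text{a.e.\ on }\Omega .
\end{equation}

\emph{Step 2: the subgroup $N$ is normal.} Let $\mathfrak n$ be the Lie algebra of $N$. For $y\in N$, the map $\Ad(y)$ acts on $\gf/\mathfrak n$ as multiplication by a positive character $\vartheta(y)$. Since $s$ is right invariant under $N$, we have $(X_ds)(xy)=\vartheta(y)(X_ds)(x)$. By~\eqref{ode0}, $X_ds$ is constant on a subset of positive measure of some coset $xN$. The level sets of a nontrivial positive character of $N$ are null, so $\vartheta=1$ and $\mathfrak n$ is an ideal.

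Consequently $N$ is unimodular, being a normal subgroup contained in $\ker\delta$. After an increasing reparametrization we may assume that $s\colon G\to\R$ is the homomorphism with $\nabla s=X_d$.

\smallskip

\emph{Step 3: the slices are Euclidean balls.} Let $\Omega_r=\Omega\cap\{s=r\}$ and $J=\{r\colon\sigma(\Omega_r)>0\}$. By the coarea formula $F'(r)=\sigma(\Omega_r)/v$, and by~\eqref{ode0}
\begin{equation}\label{ode}
\phi'=a-\kappa\phi\quad\text{a.e.\ on }J,\qquad \phi'=0\quad\text{a.e.\ off }J .
\end{equation}
Together with~\eqref{marg}, this gives for a.e.\ $r\in J$
\[
\sigma(\Omega_r)=\omega_{d-1}\,\varrho(r)^{d-1},\qquad\text{where}\quad \varrho=\frac{\sqrt{1-\phi^2}}{a-\kappa\phi}.
\]
Each level set of $s$ is isometric to $N$. Let $P(\Omega_r)$ be the perimeter of $\Omega_r$ inside it. We apply the coarea formula on $\partial^*\Omega$ with~\eqref{normal}, then~\eqref{iso} in the unimodular group $N$, and then the substitution $u=\phi(r)$ with~\eqref{ode}. This yields
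\begin{align*}
P(\Omega)&\geq\int_J\frac{P(\Omega_r)}{\sqrt{1-\phi(r)^2}}\,\dd r
\geq(d-1)\omega_{d-1}\int_J\frac{\varrho(r)^{d-2}}{\sqrt{1-\phi(r)^2}}\,\dd r\\
&=(d-1)\omega_{d-1}\int_{-1}^1(1-u^2)^{(d-3)/2}(a-\kappa u)^{1-d}\,\dd u=\int_{\partial\B}w^{1-d}\,\dd\sigma .
\end{align*}
The last integral is $I_h(v)=P(\Omega)$. So $\Omega_r$ gives equality in the isoperimetric inequality of $N$ for a.e.\ $r\in J$. By the inductive hypothesis, $N$ is isometric to $\R^{d-1}$, and $\Omega_r$ is a ball of radius $\varrho(r)$ for a.e.\ $r\in J$.

\smallskip

\emph{Step 4: the level sets of $s$ are umbilic.} By~\eqref{iso}, $\Omega$ minimizes the perimeter for its volume, so we may take it bounded and open as above. Let $r_+$ be the maximum of $s$ on $\overline\Omega$. The boundary $\partial\Omega$ is smooth near each point where this maximum is attained. By compactness there is an interval $J_0=(r_0,r_+)\subset J$ such that $\partial\Omega\cap\{s>r_0\}$ is smooth. On $J_0$ we have $|\phi|<1$, the functions $\phi$ and $\varrho$ are smooth by~\eqref{ode}, and $\varrho(r)\to0$ as $r\to r_+$. By continuity~\eqref{normal} holds at every point of $\partial\Omega\cap\{s\in J_0\}$. Hence $\partial\Omega$ is transversal there to the level sets of $s$, and $\Omega_r$ is a ball of radius $\varrho(r)$ for every $r\in J_0$.

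Let $\mathcal A$ be the Hessian of $s$ restricted to the tangent spaces of its level sets. It is left invariant, and its trace is $\Div X_d=h$. Fix $r\in J_0$, and let $c$ be a diameter of $\Omega_r$, parametrized by arc length, with endpoints $x_\pm$. Let $n_\pm$ be the outer unit normals of $\Omega_r$ at $x_\pm$ within the level set, and put $\beta=\phi(r)/\sqrt{1-\phi(r)^2}$. By~\eqref{normal} the vectors $X_d-\beta n_\pm$ are tangent to $\partial\Omega$. So they are the initial velocities of smooth curves $x_\pm(\epsilon)\in\partial\Omega_{r+\epsilon}$.

Let $\ell(\epsilon)$ be the distance between $x_+(\epsilon)$ and $x_-(\epsilon)$ in the Euclidean space $\{s=r+\epsilon\}$. This is a smooth function near $0$. Since $\ell(\epsilon)\leq2\varrho(r+\epsilon)$, with equality at $\epsilon=0$, the first variation of length gives
\[
2\varrho'(r)=\ell'(0)=\int_c\mathcal A(\dot c,\dot c)-2\beta .
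\]
Thus the mean value of $\mathcal A(\dot c,\dot c)$ is the same on all diameters of $\Omega_r$. Along a suitable sequence $r\to r_+$ the balls $\Omega_r$ shrink to a point, and at that point $\mathcal A(\omega,\omega)$ must be independent of the unit vector $\omega$. By left invariance, $\mathcal A$ is everywhere $\kappa$ times the metric.

In the coordinates given by the flow of $\nabla s$, the metric of $G$ is therefore $\dd s^2+\e^{2\kappa s}g_N$, where $g_N$ is the flat metric of $N$. It has constant curvature $-\kappa^2$.
\end{proof}

\section{The Sobolev embedding constant}\label{s:embed}

We can now determine the constant $E_\tau(p,q,\bX)$ defined in Section~\ref{s:setting}.

\begin{theorem}\label{teo:embed}
Let $1<p<q<\infty$ and $\tau\geq0$.
\begin{itemize}
\item[(i)] If $G$ is contractible, then $E_\tau(p,q,\bX)=E(p,q,d)$ for every basis $\bX$. If $\tau>0$, the constant is not attained.
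\item[(ii)] If $G$ is not contractible, then $\sup_{\bX}E_\tau(p,q,\bX)=\infty$.
\end{itemize}
\end{theorem}

For instance, by~\cite{Lieb}, on every contractible group and for $0<\alpha<d$,
\[
E_\tau\Big(\frac{2d}{d+\alpha},\frac{2d}{d-\alpha},\bX\Big)=(4\pi)^{-\alpha/2}\,\frac{\Gamma(\frac{d-\alpha}2)}{\Gamma(\frac{d+\alpha}2)}\Big(\frac{\Gamma(d)}{\Gamma(d/2)}\Big)^{\alpha/d}.
\]

The proof rests on a comparison of heat semigroups, whose deduction from an isoperimetric inequality is classical~\cite{Talenti,Bandle}. Let $\M$ be either $\R^d$ or $\Hy$, with Laplacian $\Delta_\M$ and isoperimetric profile $I_\M$. In both cases $I_\M\leq I_h$. For a function $f$, we denote by $f^*$ the decreasing rearrangement of $|f|$ on $(0,\infty)$, and by $f^\sharp$ the radial nonincreasing function on $\M$ equimeasurable with $|f|$. We write $f\prec k$ if $\int_0^sf^*\leq\int_0^sk^*$ for all $s>0$.

\begin{proposition}\label{prop:heat}
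Let $G$ be contractible. Let $f$ on $G$ and $k$ on $\M$ be nonnegative, bounded and integrable, with $k$ radial and nonincreasing. If $f\prec k$, then $\e^{-t\Ls}f\prec\e^{-t\Delta_\M}k$ for all $t>0$.
\end{proposition}

\begin{proof}
For $\epsilon>0$, let $u=(I+\epsilon\Ls)^{-1}f$ and $z=(I+\epsilon\Delta_\M)^{-1}k$. Both are nonnegative, bounded and integrable, and $z$ is radial and nonincreasing. It suffices to prove that $u\prec z$, since we may then iterate and use the $L^2$ convergence of $(I+t\Ls/n)^{-n}f$ to $\e^{-t\Ls}f$, and likewise on $\M$.

Let $U$, $Z$ and $K$ be the primitives of $u^*$, $z^*$ and $k^*$ which vanish at $0$, and let $m(\theta)=\lambda(\{u>\theta\})$. Testing the equation of $u$ with $(u-\theta)_+$ and differentiating, we get for a.e.\ $\theta\in(0,\|u\|_\infty)$
\[
-\epsilon\frac{\dd}{\dd\theta}\int_{\{u>\theta\}}|\nabla u|^2\,\dd\lambda=\int_{\{u>\theta\}}(f-u)\,\dd\lambda\leq(K-U)(m(\theta)).
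\]
By Theorem~\ref{teo:iso}, the coarea formula and the Cauchy--Schwarz inequality,
\[
\epsilon I_\M(m(\theta))^2\leq\epsilon P(\{u>\theta\})^2\leq-m'(\theta)\,(K-U)_+(m(\theta)).
\]
Dividing by the left hand side and integrating over $(u^*(s_2),u^*(s_1))$, we find
\[
u^*(s_1)-u^*(s_2)\leq\int_{s_1}^{s_2}\frac{(K-U)_+}{\epsilon I_\M^2}\,\dd s,\qquad 0<s_1<s_2 .
\]
So $u^*$ is locally Lipschitz and $-\epsilon I_\M^2U''\leq(K-U)_+$. On the other hand, integrating the equation of $z$ over centred balls gives $-\epsilon I_\M^2Z''=K-Z\geq0$.

It follows that $W=U-Z$ is convex on every interval where it is positive. Moreover $W(0)=0$, and $\lim_{s\to\infty}W(s)\leq0$ because $\int u\leq\int f\leq\int k=\int z$. Hence $W\leq0$.
\end{proof}

Proposition~\ref{prop:heat}, the Hardy--Littlewood rearrangement inequality and monotone convergence give
\begin{equation}\label{bilinear}
\int_G(\e^{-t\Ls}f)\,\varphi\,\dd\lambda\leq\int_\M(\e^{-t\Delta_\M}f^\sharp)\,\varphi^\sharp
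\end{equation}
for all nonnegative $f$ and $\varphi$, each belonging to some $L^r(\lambda)$ with $r<\infty$.

\begin{proof}[Proof of Theorem~\ref{teo:embed}]
(i) The operator~\eqref{sub} has a positive kernel, so it suffices to consider nonnegative functions. By~\eqref{sub} and~\eqref{bilinear} with $\M=\R^d$,
\[
\int_G\big((\tau I+\Ls)^{-\alpha/2}f\big)\varphi\,\dd\lambda\leq\int_{\R^d}(\Delta^{-\alpha/2}f^\sharp)\,\varphi^\sharp\leq E(p,q,d)\,\|f\|_{L^p(\lambda)}\|\varphi\|_{L^{q'}(\lambda)} .
\]
If $\tau>0$ and $f,\varphi\neq0$, the first inequality is strict, because $\e^{-\tau t}<1$. This proves the upper bound, and that it is not attained when $\tau>0$.

For the lower bound, identify $\gf$ with $\R^d$ through $\bX$. Take nonnegative $f,\varphi\in C_c(\R^d)$, and for small $\epsilon$ define functions supported near $e$ by $f_\epsilon(\exp\epsilon\xi)=f(\xi)$ and $\varphi_\epsilon(\exp\epsilon\xi)=\varphi(\xi)$. By the small-time asymptotics of the heat kernel $p_t$ of $\Ls$,
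\[
\lim_{\epsilon\to0}\epsilon^d\,p_{\epsilon^2t}(\exp\epsilon\xi,\exp\epsilon\xi')=(4\pi t)^{-d/2}\e^{-|\xi-\xi'|^2/4t}.
\]
Hence~\eqref{sub} and Fatou's lemma give
\[
\liminf_{\epsilon\to0}\epsilon^{-d-\alpha}\int_G\big((\tau I+\Ls)^{-\alpha/2}f_\epsilon\big)\varphi_\epsilon\,\dd\lambda\geq\int_{\R^d}(\Delta^{-\alpha/2}f)\,\varphi .
\]
Since $\epsilon^{-d-\alpha}\|f_\epsilon\|_{L^p(\lambda)}\|\varphi_\epsilon\|_{L^{q'}(\lambda)}\to\|f\|_{p}\|\varphi\|_{q'}$, we get $E_\tau(p,q,\bX)\geq E(p,q,d)$.

(ii) Now $G$ contains a circle subgroup $C$. Choose an $\Ad(C)$-invariant inner product on $\gf$, and an orthonormal basis with $X_1$ tangent to $C$. Let $\bX_\epsilon=\{\epsilon^{-1}X_1,X_2,\dots,X_d\}$, with Laplacian $\Ls_\epsilon$ and Riemannian measure $\epsilon\lambda$. Right translations by $C$ are isometries for all these metrics, so the space of functions which they fix is preserved by each $\Ls_\epsilon$. On this space $\Ls_\epsilon$ does not depend on $\epsilon$. Testing on one such function, we find $c>0$ such that $E_\tau(p,q,\bX_\epsilon)\geq c\,\epsilon^{1/q-1/p}$, which is unbounded as $\epsilon\to0$.
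\end{proof}

So far we have only used the Euclidean model. The hyperbolic one gives more when $h>0$, and in particular allows negative shifts.

\begin{corollary}\label{cor:hyp}
Let $G$ be contractible.
\begin{itemize}
\item[(i)] For every $t>0$, $p_t(e,e)$ is at most the diagonal value of the heat kernel of $\Hy$ at time $t$.
\item[(ii)] The first Dirichlet eigenvalue of a bounded domain in $G$ is at least that of a ball of the same volume in $\Hy$.
\item[(iii)] If $d\geq3$, $q=2d/(d-2)$ and $u\in C_c^\infty(G)$, then
\[
\|u\|_{L^q(\lambda)}^2\leq E(2,q,d)^2\Big(\|\nabla u\|_{L^2(\lambda)}^2-c_d\,h^2\|u\|_{L^2(\lambda)}^2\Big),
\]
where $c_3=\frac14$ and $c_d=\frac{d(d-2)}{4(d-1)^2}$ for $d\geq4$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\M=\Hy$. For (i), take in~\eqref{bilinear} the normalized characteristic functions of balls shrinking to $e$. Theorem~\ref{teo:iso} and the coarea formula give the P\'olya--Szeg\H o inequality $\|\nabla u^\sharp\|_{2}\leq\|\nabla u\|_{2}$. This proves (ii) and reduces (iii) to $\Hy$. There it is the Euclidean Sobolev inequality after a conformal change of metric if $d\geq4$, and the theorem of Benguria, Frank and Loss~\cite{BFL} if $d=3$.
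\end{proof}

If $G$ is solvable, $h^2/4$ is the bottom of the spectrum of $\Ls$, see~\cite{HMM}. Thus on every simply connected solvable group of dimension three, both constants in (iii) are optimal.

\section{A Moser--Trudinger inequality}\label{s:MT}

The same comparison applies at the limiting order $\alpha=d/p$. For $p\in(1,\infty)$ and $\gamma>0$, let
\[
\Phi_\gamma(r)=\sum_{k\geq p-1}\frac{\gamma^k}{k!}\,r^{p'k},\qquad r\geq0 .
\]
For $\tau>0$, let $M_\tau(\gamma,G)$ be the supremum of $\int_G\Phi_\gamma(|u|)\,\dd\lambda$ over all $u\in L^p_{d/p}(\lambda)$ with $\|(\tau I+\Ls)^{d/2p}u\|_{L^p(\lambda)}\leq1$. Lam and Lu~\cite{LL} proved that $M_\tau(\gamma,\R^d)$ is finite up to and including Adams' exponent
\[
\gamma_0=\frac1{\omega_d}\bigg(\frac{2^{d/p}\pi^{d/2}\,\Gamma(d/2p)}{\Gamma(d/2p')}\bigg)^{p'} .
\]

\begin{theorem}
If $G$ is contractible, then $M_\tau(\gamma,G)\leq M_\tau(\gamma,\R^d)$ for every basis $\bX$ and all $\gamma,\tau>0$. In particular, $M_\tau(\gamma_0,G)$ is bounded independently of the group and of the metric.
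\end{theorem}

\begin{proof}
Let $u=(\tau I+\Ls)^{-d/2p}f$ with $\|f\|_{L^p(\lambda)}\leq1$, and let $z=(\tau I+\Delta)^{-d/2p}f^\sharp$ on $\R^d$. Taking for $\varphi$ in~\eqref{bilinear} the characteristic function of an arbitrary set of finite measure, and using~\eqref{sub}, we get $u\prec z$. The function $\Phi_\gamma$ is convex, increasing and vanishes at $0$. Hence $\int_G\Phi_\gamma(|u|)\,\dd\lambda\leq\int_{\R^d}\Phi_\gamma(z)\leq M_\tau(\gamma,\R^d)$.
\end{proof}

\section{The case of general measures}\label{s:gen}

Let $\chi$ be a continuous positive character of $G$. As in~\cite{BPTV,BPV}, consider the measure $\mu_\chi=\chi\delta^{-1}\lambda$ and the operator
\[
\Delta_\chi=-\sum_{j=1}^d\big(X_j^2+(X_j\chi)(e)X_j\big),
\]
which is symmetric on $L^2(\mu_\chi)$. Its potentials are defined as in~\eqref{sub}. When $\chi\neq\delta$, they do not map $L^p(\mu_\chi)$ into $L^q(\mu_\chi)$, and the measure on the target space has to be changed~\cite{BPTV}. After this change the best constant is again the Euclidean one.

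\begin{theorem}
Let $G$ be contractible, $1<p<q<\infty$ and $\alpha=d(\frac1p-\frac1q)$. If $\tau\geq\cf(\chi\delta^{-1})\,\cf(\delta)$, then
\[
\|(\tau I+\Delta_\chi)^{-\alpha/2}\|_{L^p(\mu_\chi)\to L^q(\mu_{\chi^{q/p}\delta^{1-q/p}})}=E(p,q,d).
\]
\end{theorem}

\begin{proof}
Put $\eta=\chi\delta^{-1}$, and let $\xi=\nabla\eta(e)$ and $\zeta=\nabla\delta(e)$, regarded as elements of $\gf$. Multiplication by $\eta^{1/p}$ maps the two spaces in the statement isometrically onto $L^p(\lambda)$ and $L^q(\lambda)$. A direct computation gives
\begin{equation}\label{conj}
\eta^{1/p}\Delta_\chi\eta^{-1/p}=\Ls-Y+\frac{|\xi|^2}{pp'}+\frac{\langle\xi,\zeta\rangle}{p},\qquad Y=\Big(1-\frac2p\Big)\xi .
\end{equation}
By~\eqref{modular}, the right translation $\e^{tY}$ multiplies the measure of every level set by $\e^{-t\langle Y,\zeta\rangle}$. Since $s\mapsto\int_0^sf^*$ is concave and nondecreasing, it follows that $\e^{tY}f\prec\e^{tb}f$ for $t>0$, where $b=\max(0,-\langle Y,\zeta\rangle)$. Proposition~\ref{prop:heat} and Trotter's product formula then give
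\[
\e^{-t(\Ls-Y)}f\prec\e^{tb}\,\e^{-t\Delta}f^\sharp
\]
for nonnegative, bounded and integrable $f$. Moreover,
\[
\tau+\frac{\langle\xi,\zeta\rangle}{p}-b=\tau+\min\Big(\frac{\langle\xi,\zeta\rangle}{p},\frac{\langle\xi,\zeta\rangle}{p'}\Big)\geq\tau-|\xi||\zeta|\geq0 .
\]
Hence~\eqref{bilinear} holds, with $\M=\R^d$, for the semigroup $\eta^{1/p}\e^{-t(\tau I+\Delta_\chi)}\eta^{-1/p}$ in place of $\e^{-t\Ls}$. The upper bound follows as in Theorem~\ref{teo:embed}.

By~\eqref{conj} with $p=2$, the heat kernel of $\Delta_\chi$ with respect to $\lambda$ is $\e^{-ct}\eta(x)^{-1/2}p_t(x,y)\eta(y)^{1/2}$ for a real constant $c$. The additional factors tend to $1$ under the rescaling used in the proof of Theorem~\ref{teo:embed}, which therefore gives the lower bound as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADNR} M. Agnoletto, M. F. Da Silva, S. Nardulli, R. Resende, \emph{The generalized Cartan--Hadamard conjecture}, arXiv:2610.37817.

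\bibitem{AW} R. Azencott, E. N. Wilson, \emph{Homogeneous manifolds with negative curvature. I}, Trans. Amer. Math. Soc. 215 (1976), 323--362.

\bibitem{Bandle} C. Bandle, \emph{Isoperimetric Inequalities and Applications}, Pitman, 1980.

\bibitem{BFL} R. D. Benguria, R. L. Frank, M. Loss, \emph{The sharp constant in the Hardy--Sobolev--Maz'ya inequality in the three dimensional upper half-space}, Math. Res. Lett. 15 (2008), 613--622.

\bibitem{BPTV} T. Bruno, M. M. Peloso, A. Tabacco, M. Vallarino, \emph{Sobolev spaces on Lie groups: embedding theorems and algebra properties}, J. Funct. Anal. 276 (2019), 3014--3050.

\bibitem{BPV} T. Bruno, M. M. Peloso, M. Vallarino, \emph{The Sobolev embedding constant on Lie groups}, Nonlinear Anal. 216 (2022), 112707.

\bibitem{CGW} S. Chen, M. Ghomi, P. Wang, \emph{The isoperimetric inequality and CMC hypersurfaces in Cartan--Hadamard manifolds}, arXiv:2609.20517.

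\bibitem{FMP} A. Figalli, F. Maggi, A. Pratelli, \emph{A mass transportation approach to quantitative isoperimetric inequalities}, Invent. Math. 182 (2010), 167--211.

\bibitem{Gromov} M. Gromov, Appendix I in V. D. Milman, G. Schechtman, \emph{Asymptotic Theory of Finite Dimensional Normed Spaces}, Lecture Notes in Math. 1200, Springer, 1986.

\bibitem{HMM} W. Hebisch, G. Mauceri, S. Meda, \emph{Spectral multipliers for sub-Laplacians with drift on Lie groups}, Math. Z. 251 (2005), 899--927.

\bibitem{JTZ} Y. Jing, C.-M. Tran, R. Zhang, \emph{A nonabelian Brunn--Minkowski inequality}, Geom. Funct. Anal. 33 (2023), 1048--1100.

\bibitem{Kalaj} D. Kalaj, \emph{The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type}, arXiv:2607.20055.

\bibitem{Knothe} H. Knothe, \emph{Contributions to the theory of convex bodies}, Michigan Math. J. 4 (1957), 39--52.

\bibitem{LL} N. Lam, G. Lu, \emph{A new approach to sharp Moser--Trudinger and Adams type inequalities: a rearrangement-free argument}, J. Differential Equations 255 (2013), 298--325.

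\bibitem{LM} G. P. Leonardi, S. Masnou, \emph{On the isoperimetric problem in the Heisenberg group $\mathbb H^n$}, Ann. Mat. Pura Appl. 184 (2005), 533--553.

\bibitem{Lieb} E. H. Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. 118 (1983), 349--374.

\bibitem{Maggi} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{McC} M. McCrudden, \emph{On the Brunn--Minkowski coefficient of a locally compact unimodular group}, Proc. Cambridge Philos. Soc. 65 (1969), 33--45.

\bibitem{Morgan} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. 355 (2003), 5041--5052.

\bibitem{MHH} F. Morgan, S. Howe, N. Harman, \emph{Steiner and Schwarz symmetrization in warped products and fiber bundles}, Rev. Mat. Iberoam. 27 (2011), 909--918.

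\bibitem{OAI} OpenAI, \emph{Generalized Cartan--Hadamard isoperimetry and Euclidean equality rigidity}, preprint, 2026, github.com/openai/math.

\bibitem{PS} N. Peyerimhoff, E. Samiou, \emph{The Cheeger constant of simply connected, solvable Lie groups}, Proc. Amer. Math. Soc. 132 (2004), 1525--1529.

\bibitem{Pittet} C. Pittet, \emph{The isoperimetry of homogeneous Riemannian manifolds}, J. Differential Geom. 54 (2000), 255--302.

\bibitem{Ritore} M. Ritor\'e, \emph{Isoperimetric Inequalities in Riemannian Manifolds}, Progress in Mathematics 348, Birkh\"auser, 2023.

\bibitem{Schmidt} E. Schmidt, \emph{Die Brunn--Minkowskische Ungleichung und ihr Spiegelbild sowie die isoperimetrische Eigenschaft der Kugel in der euklidischen und nichteuklidischen Geometrie. I}, Math. Nachr. 1 (1948), 81--157.

\bibitem{Talenti} G. Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 3 (1976), 697--718.

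\bibitem{WY} J. Wu, F. Yang, \emph{Sharp Young inequalities on locally compact groups}, arXiv:2612.03250.

\end{thebibliography}

\end{document}
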